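\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,bbm}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newtheorem*{remark*}{Remark}

\def\Z{\mathbb Z}\def\N{\mathbb N}\def\CC{\mathbb C}\def\FF{\mathbb F}
\def\A{\mathbb A}\def\P{\mathbb P}\def\TT{\mathbb T}\def\LL{\mathbb L}
\def\1{\mathbbm 1}\def\M{\mathrm M}\def\OO{\mathcal O}
\def\Gm{{\mathbb G_m}}\def\Et{\widetilde{\mathbb E}}
\def\SH{\mathcal{SH}}\def\Sp{\mathrm{Sp}}\def\Sm{\mathrm{Sm}}
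\def\veff{\mathrm{veff}}\def\map{\mathrm{map}}\def\Map{\mathrm{Map}}
\def\NAlg{\mathrm{NAlg}}\def\NSym{\mathrm{NSym}}\def\Sym{\mathrm{Sym}}
\def\THH{\mathrm{THH}}\def\TC{\mathrm{TC}}\def\TP{\mathrm{TP}}
\def\TCm{\mathrm{TC}^{\mathrm{mot}}}\def\Orb{\mathrm{Orb}}
\def\MGL{\mathrm{MGL}}\def\MU{\mathrm{MU}}\def\KGL{\mathrm{KGL}}
\def\kgl{\mathrm{kgl}}\def\ku{\mathrm{ku}}\def\Be{\mathrm{Be}}
\def\Fil{\mathrm{Fil}}\def\gr{\mathrm{gr}}\def\can{\mathrm{can}}
\def\fib{\mathrm{fib}}\def\Tot{\mathrm{Tot}}\def\Spec{\mathrm{Spec}\,}
\def\Einf{\mathcal E_\infty}
\DeclareMathOperator*{\colim}{colim}

\title[Motivic topological cyclic homology]{Motivic topological cyclic homology, syntomic cohomology and algebraic $K$-theory}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 14F42, 19D55; Secondary: 14F30, 55P91}

\begin{document}

\begin{abstract}
Fix a prime $p$ and a field or Dedekind domain in which $p$ is invertible. We construct a cyclotomic structure on the tensor $\Gm\odot E$ of any normed motivic spectrum $E$, and with it a motivic topological cyclic homology $\TCm(E)$. For very effective $E$, its Betti realization is $p$-adically the usual topological cyclic homology.

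For every commutative ring $R$, we prove that the slices of $\TCm(\M R)/p^r$ are given by the syntomic complexes $\Z_p(i)(R)/p^r$ of Bhatt--Morrow--Scholze. When $R$ is the ring of integers of $\CC_p$ we identify the entire spectrum:
\[ \TCm(\M\OO_{\CC_p})^\wedge_p\simeq \kgl^\wedge_p . \]
Thus $p$-adic algebraic $K$-theory is the motivic topological cyclic homology of motivic cohomology.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Topological Hochschild homology owes most of its applications to two pieces of structure, the circle action and the Frobenius. From them one builds topological cyclic homology \cite{BHM,NS}, the main tool for computing $p$-adic algebraic $K$-theory. Bhatt, Morrow and Scholze \cite{BMS} found a filtration on $\TC(R;\Z_p)$ whose graded pieces are the syntomic complexes $\Z_p(i)(R)[2i]$. It is called motivic by analogy with the slice filtration on $K$-theory, but it is defined by descent and involves no motivic homotopy theory.

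Hochschild homology has only recently been studied within motivic homotopy theory. Dundas, Hill, Ormsby and {\O}stv{\ae}r \cite{DHOO} computed the tensor of $\M\FF_p$ with the simplicial circle. Bachmann, Burklund, Dundas and {\O}stv{\ae}r \cite{BBDO} proposed instead the tensor $\Gm\odot E$ formed in normed spectra, and proved B\"okstedt periodicity for $\Gm\odot\M\FF_2$ over algebraically closed fields. Cranford \cite{Cranford} has made further calculations of this kind over $\CC$ at the prime $2$. These results concern the underlying ring spectra. They leave open whether $\Gm\odot E$ has a Frobenius, and whether it has any relation to $K$-theory. We answer both questions.

Throughout, $S$ is the spectrum of a field or of a Dedekind domain in which $p$ is invertible. Let $\1_r$ be the Moore spectrum $\1/p^r$ if $p=2$, and its plus part if $p$ is odd.

\begin{introthm}\label{thm:A}
For every normed spectrum $E$ over $S$, the tensor $\Gm\odot E$ carries a natural cyclotomic structure, which defines an $\Einf$-ring $\TCm(E)\in\SH(S)$. On very effective normed spectra, the functor $\TCm(-)\otimes\1_r$ takes values in $\Sigma^{-1}\SH(S)^\veff$ and commutes with sifted colimits and with base change. Over $\CC$, its Betti realization is $\TC(\Be(-))/p^r$.
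\end{introthm}

In particular, $\TC(\mathbb S)$, $\TC(\MU)$ and $\TC(\Z)$ are $p$-adically the realizations of motivic spectra over $\Z[1/p]$. For the sphere we obtain a motivic form of the B\"okstedt--Hsiang--Madsen splitting (Proposition \ref{prop:sphere}).

Our main results concern the motivic cohomology spectrum $\M R$ with coefficients in a commutative ring $R$. The ring $R$ is unrelated to the base $S$, and the interesting case is the one where $p$ is not invertible in $R$.

\begin{introthm}\label{thm:B}
For every animated commutative ring $R$, the spectrum $\TCm(\M R)/p^r$ is effective, and there are natural equivalences
\[ s_i\bigl(\TCm(\M R)/p^r\bigr)\simeq \Sigma^{2i,i}\,\M\bigl(\Z_p(i)(R)/p^r\bigr). \]
Over $\CC$, the $p$-completed Betti realization of the slice filtration on $\TCm(\M R)$ is the Bhatt--Morrow--Scholze filtration on $\TC(R;\Z_p)$.
\end{introthm}

\begin{introthm}\label{thm:C}
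Let $\OO_{\CC_p}$ be the ring of integers of $\CC_p$, and let $\kgl=f_0\KGL$. There is an equivalence of motivic spectra over $S$
\[ \TCm(\M\OO_{\CC_p})^\wedge_p\simeq\kgl^\wedge_p. \]
In particular $K(V)^\wedge_p\simeq\map(\Sigma^\infty_+V,\TCm(\M\OO_{\CC_p}))^\wedge_p$ for every smooth $S$-scheme $V$.
\end{introthm}

Theorem \ref{thm:C} is a motivic instance of chromatic redshift. What it recovers is the $K$-theory of $V$ itself, with no \'etale localization.

We now describe the proofs. The Frobenius comes from the norm along the finite \'etale cover $S\to B\mu_p$. This part follows the topological constructions of \cite{ABGHLM} and \cite[\S IV.2]{NS}.

The first real difficulty is that $\TC$ is made of infinite limits, which effectivity, base change and Betti realization do not respect. We show that if a cyclotomic spectrum is tensored with suitable coefficients, its Frobenius vanishes on the ideal generated by the Euler class. Its $\TC$ is then a colimit. The model for this argument is the finiteness theorem of Clausen, Mathew and Morrow \cite[\S2]{CMM}.

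The second difficulty is to control $\Gm\odot\M R$ for all $R$. We avoid power operations, and we do not use the calculations of \cite{BBDO}. Instead we identify $\Gm\odot\1[\N]$ with a space of monic polynomials, which is a form of the Dold--Thom theorem. We then descend along $\Gm\odot\MGL\to\MGL$, as Hahn, Raksit and Wilson \cite{HRW} do along $\THH(\MU)\to\MU$. It follows that the slices of $\TCm(\M R)/p^r$ do not depend on the base. Over $\CC$ we identify them using Levine's comparison theorem \cite{Levine}.

\begin{remark*}
Over $\CC$, cellular $p$-complete motivic spectra can be modelled by filtered spectra \cite{GIKR}; see \cite{Emming} for the slice filtration in this model. The filtered spectra of \cite{BMS,HRW} and the cyclotomic synthetic spectra of Antieau and Riggenbach \cite{AR} can therefore be read as $\CC$-motivic objects, and they are the closest precedents for $\TCm$. There the filtration is the input. Here it is the output of a geometric construction, which also applies over arithmetic bases and to spectra that are not cellular.

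We do not construct a $K$-theory of normed spectra mapping to $\TCm$. Nor do we claim that the equivalence of Theorem \ref{thm:C} is one of $\Einf$-rings.
\end{remark*}

\subsection{Organization}
Section 2 collects background on slices, norms and equivariant spectra. Section 3 constructs $\TCm$ and proves Theorem \ref{thm:A}. Section 4 studies $\Gm\odot\M R$. Theorems \ref{thm:B} and \ref{thm:C} are proved in Section 5.

\subsection{Notation and conventions}
\begin{itemize}
\item A \emph{base} is the spectrum of a field or Dedekind domain in which $p$ is invertible. Every base maps to $S_0=\Spec\Z[1/p]$.
\item $\SH(S)^\veff$ is generated under colimits and extensions by the $\Sigma^\infty_+V$ with $V\in\Sm_S$. It is the connective part of the \emph{effective $t$-structure} on effective spectra.
\item The \emph{$n$-connective} spectra are generated under colimits and extensions by the $\Sigma^{n+j,j}\Sigma^\infty_+V$ with $j\in\Z$. We write $f_j$ for effective covers and $s_j$ for slices.
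\item $\M\Z$ is Spitzweck's motivic cohomology spectrum \cite{Spitzweck}, and $\M C=\M\Z\otimes_\Z C$ for $C\in D(\Z)$.
\item The plus part of a $\Z[1/2]$-local spectrum is the summand on which $\langle-1\rangle=1$.
\item $\Be$ denotes complex Betti realization, and $\LL$ denotes the cotangent complex.
\end{itemize}

\section{Preliminaries}

\subsection{Connectivity and slices}
We use three facts about connectivity.
\begin{itemize}
\item[(C1)] If $Y$ is $n$-connective, then the sheaves $\underline\pi_{i+j,j}Y$ vanish for $i<n-\dim S$ \cite{Morel,SS,Druzhinin}. Conversely, $Y$ is $n$-connective if they vanish for $i<n$ and all $j$.
\item[(C2)] Over a noetherian scheme of finite dimension, a spectrum is zero, connective, effective or very effective if and only if its pullbacks to all residue fields are \cite[Proposition B.3]{BH}.
\item[(C3)] Over a field, $f_j$ sends $n$-connective spectra into $\Sigma^{n+j,j}\SH^\veff$; compare \cite[Proposition 4]{Bslices}. Indeed, take $n=j=0$. By (C1), the negative truncation of $f_0Y$ in the effective $t$-structure has no homotopy sheaves in weight zero, so it vanishes.
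\end{itemize}
By (C1), the spectrum $\map(\Sigma^{j,j}\Sigma^\infty_+V,Y)$ is $(n-1-\dim V)$-connective when $Y$ is $n$-connective. In particular, a tower whose connectivity tends to infinity has zero limit.

\begin{lemma}\label{lem:limit}
Let $\cdots\to Y_1\to Y_0\to Y_{-1}=0$ be a tower with $\fib(Y_n\to Y_{n-1})\in\Sigma^n\SH(S)^\veff$. Then $F_n=\fib(\lim Y\to Y_{n-1})$ lies in $\Sigma^n\SH(S)^\veff$.
\end{lemma}
\begin{proof}
The spectrum $\map(\Sigma^{j,j}\Sigma^\infty_+V,F_m)$ is $(m-2-\dim V)$-connective. So on the small Nisnevich site of $V$, the homotopy sheaves of $F_n$ and $F_n/F_m$ agree in a range that grows with $m$. By (C1), $F_n$ is $(n-1)$-connective.

Now pull the $F_n$ back to a residue field. Since $F_n/F_m$ is effective, $F_n/f_0F_n$ does not depend on $n$. By (C3) it is $(n-1)$-connective for all $n$, hence zero. Thus $F_{n+1}=f_0F_{n+1}$ lies in $\Sigma^n\SH^\veff$, and therefore so does $F_n$. We conclude by (C2).
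\end{proof}

We have $s_0\1\simeq\M\Z$ \cite[Theorem B.4]{BH}, so slices are naturally $\M\Z$-modules. The functor $\M$ from $D(\Z)$ to $\M\Z$-modules is fully faithful and commutes with base change. Over $\CC$ we have $\Be(\M C)\simeq C$.

\begin{definition}
A spectrum $Y$ has \emph{constant slices} if it is effective and each $\M\Z$-module $s_jY$ has the form $\Sigma^{2j,j}\M(\sigma_jY)$ with $\sigma_jY\in D(\Z)$. It is \emph{convergent} if, in addition, the connectivity of $f_jY$ tends to infinity with $j$.
\end{definition}

\begin{lemma}\label{lem:constant}
\begin{enumerate}
\item Spectra with constant slices form a localizing subcategory that is stable under $\Sigma^{1,1}$.
\item Base change preserves such spectra, their slice filtrations and the complexes $\sigma_j$.
\item Convergent spectra form a thick subcategory that is stable under $\Sigma^{1,1}$. Suppose that $Y$ has constant slices, and that for every $n$ there is a map in either direction between $Y$ and a convergent spectrum with $n$-connective cofiber. Then $Y$ is convergent.
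\end{enumerate}
\end{lemma}
\begin{proof}
(1) holds because $s_j$ preserves colimits and $\M$ is fully faithful. For (2), the pullback of $f_jY$ is $j$-effective. The pullback of $Y/f_jY$ is a finite extension of spectra $\Sigma^{2i,i}\M C$ with $i<j$, so it is killed by $f_j$. By (2), (C2) and (C3), the functor $f_j$ preserves the connectivity of spectra with constant slices. This gives (3).
\end{proof}

For $Y\in\SH(\CC)$ we put
\[ \Fil^jY=\Be(f_jY)^\wedge_p,\qquad \gr^jY=\Be(s_jY)^\wedge_p . \]
The second functor takes values in $D(\Z)$, and it equals $(\sigma_jY)^\wedge_p[2j]$ if $Y$ has constant slices. If $Y$ is very effective, then $\Fil^jY$ is $j$-connective by (C3).

\begin{theorem}[{Levine \cite[Theorem 7.1]{Levine}}]\label{thm:levine}
For every effective $Y\in\SH(\CC)$, the map $\map(\1,Y/p)\to\Be(Y/p)$ is an equivalence.
\end{theorem}

It follows that $\Fil^jY\simeq\map(S^{0,j},Y)^\wedge_p$ for all $Y$. Hence $\Fil^j$ and $\gr^j$ preserve limits.

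\subsection{Normed spectra and tensors}\label{subsec:normed}
The category $\NAlg(S)$ of normed spectra is presentable. The forgetful functor to $\SH(S)$ preserves limits and sifted colimits, and the one to $\Einf$-rings preserves all colimits \cite[Proposition 7.6]{BH}. The free normed spectrum is $\NSym(Y)=\bigoplus_nD_n(Y)$, where $D_n(Y)$ is a motivic colimit of norms of $Y$ of degree $n$ \cite[\S16.4]{BH}. The functor $D_n$ commutes with arbitrary base change \cite[\S5]{BEH}, and it sends $\Sigma^{2d,d}\SH^\veff$ into $\Sigma^{2nd,nd}\SH^\veff$ \cite[\S13]{BH}.

For $V\in\Sm_S$, the tensor $V\odot-$ is the left adjoint of the cotensor $(-)^V$ on $\NAlg(S)$ \cite[\S2.1]{BBDO}. It sends $\NSym(Y)$ to $\NSym(\Sigma^\infty_+V\otimes Y)$, so that
\begin{equation}\label{eq:resolution}
V\odot E\simeq\bigl|\NSym(\Sigma^\infty_+V\otimes\NSym^\bullet E)\bigr| .
\end{equation}
In particular, $V\odot E$ is very effective if $E$ is. For a map $B\to E$ of normed spectra we put
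\[ \Gm\odot^BE=(\Gm\odot E)\otimes_{\Gm\odot B}B . \]
This is the tensor in normed $B$-algebras, and it commutes with extension of scalars.

\begin{lemma}\label{lem:tensor-real}
\begin{enumerate}
\item For a morphism of bases $g\colon S'\to S$, the functor $g_*\colon\NAlg(S')\to\NAlg(S)$ has a left adjoint. It is given by $g^*$ on underlying spectra and commutes with tensors.
\item Over $\CC$ there is an equivalence of $\Einf$-rings $V(\CC)\otimes\Be(E)\to\Be(V\odot E)$, natural in $V$ and $E$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The left adjoint sends $\NSym(Y)$ to $\NSym(g^*Y)\simeq g^*\NSym(Y)$, and free objects generate under sifted colimits. It commutes with tensors because $g_*$ commutes with cotensors.

(2) The map is obtained by realizing the unit $E\to(V\odot E)^V$. By \eqref{eq:resolution}, it is enough to show that $\Sym(\Be Y)\to\Be(\NSym Y)$ is an equivalence. Both sides preserve sifted colimits, so we may take $Y=\Sigma^{-2j,-j}\Sigma^\infty_+U$. Then $D_n(Y)$ is the Thom spectrum of $-j$ times the permutation bundle on the geometric Borel construction of $U^n$ \cite[\S6]{BEH}. This realizes to the corresponding Thom spectrum over $U(\CC)^n_{h\Sigma_n}$, which is $\Sym^n(\Be Y)$.
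\end{proof}

A \emph{normed monoid} is a presheaf of spaces on $\Sm_S$ with finite \'etale transfers. In other words, it is a product-preserving functor on the category of spans with finite \'etale forward maps; see \cite[\S3]{Bmackey} and \cite{BHop}. The free normed monoid on $V$ sends $U$ to the groupoid of finite \'etale $U$-schemes with a map to $V$. \'Etale sheaves of commutative monoids form a full subcategory \cite[Corollary C.13]{BH}.

The functor $\Omega^\infty$ takes normed spectra to normed monoids and commutes with cotensors. Its left adjoint $\1[-]$ therefore commutes with tensors. On underlying objects $\1[-]$ is $\Sigma^\infty_+$, because this is true on free objects by the formula for $\NSym$.

\begin{lemma}\label{lem:MR}
The functor $R\mapsto\M R$ lifts to a colimit-preserving functor from animated commutative rings to normed $\M\Z$-algebras. A normed $\M\Z$-algebra $E$ whose underlying module is $\M C$, with $C$ discrete, is canonically equivalent to $\M(\pi_{0,0}E)$.
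\end{lemma}
\begin{proof}
For such $E$, the normed monoid $\Omega^\infty E$ is a constant sheaf of sets. Hence $\Map(\M\Z\otimes\1[\N^n],E)\simeq(\pi_{0,0}E)^n$. So the algebras $\M\Z\otimes\1[\N^n]$ span a copy of the category of finitely generated polynomial rings, and the inclusion preserves finite coproducts. We extend it by sifted colimits. Then $\Map(\M R,E)\simeq\Map(R,\pi_{0,0}E)$, which gives the last claim.
\end{proof}

\subsection{Equivariant spectra}\label{subsec:equivariant}
We write $\TT$ for $\Gm$ regarded as an acting group, and $\SH^\TT(S)=\SH(B\TT)$ for the category of \cite{Hoyois6}. Objects of $\SH(S)$ are given the trivial action. The right adjoint $\Gamma$ of this functor preserves colimits. Let $e\colon S\to B\TT$ be the base point and put $u=e^*$. Let $q\colon B\TT\to B\TT$ be induced by the $p$-th power map, so that $\Gamma q_*\simeq\Gamma$.

Let $L$ be the standard character. Let $a_n\colon S^{-L^n}\to\1$ be dual to the zero section of $L^n=L^{\otimes n}$, and put $a=a_1$ and $b=a_p=q^*a$. The map $L\to L^p$, $z\mapsto z^p$, gives a factorization
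\begin{equation}\label{eq:psi}
b\colon S^{-L^p}\xrightarrow{\psi}S^{-L}\xrightarrow{a}\1 .
\end{equation}
The map $u\psi$ has degree $p_\epsilon=\sum_{i=0}^{p-1}\langle-1\rangle^i$ \cite{DI}. This element acts nilpotently on $\1_r$. Indeed, $2_\epsilon^2=2\cdot2_\epsilon$, and $p_\epsilon=p$ on the plus part.

Since $L\smallsetminus0=\TT$, we have $X/a\simeq e_*uX$, and therefore
\begin{equation}\label{eq:moda}
\Gamma(S^{nL}\otimes X/a)\simeq\Sigma^{2n,n}uX .
\end{equation}
The completion $X^\wedge_a=\lim_mX/a^m$ is the localization at the maps inverted by $u$.

By a \emph{realization} $\rho$ we mean either pullback along a morphism of bases, or Betti realization over $\CC$. The equivariant form of the latter is the functor $\SH^\TT(\CC)\to\Sp^{S^1}$ to genuine $S^1$-spectra induced by $V\mapsto V(\CC)$. It exists because passage to fixed points preserves Nisnevich squares. All the notation above makes sense in $\Sp^{S^1}$. A realization is symmetric monoidal, preserves colimits, and is compatible with trivial actions, $u$, $q^*$ and the $a_n$.

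\section{Cyclotomic motivic spectra}

Put $\Et=\1[a_n^{-1}:n\in\Z,\ p\nmid n]$ and $\Phi X=q_*(\Et\otimes X)$. This is the functor of geometric $\mu_p$-fixed points; compare \cite{GH}.

\begin{definition}
A \emph{cyclotomic motivic spectrum} is an object $X\in\SH^\TT(S)$ together with a map $\varphi\colon X\to\Phi X$.
\end{definition}

As in \cite{NS}, the map $\varphi$ is not required to be invertible. By adjunction it is the same as a map $\Et\otimes q^*X\to\Et\otimes X$. Hence colimits, tensor products and realizations of cyclotomic motivic spectra are computed on underlying objects. Every $Y\in\SH(S)$ is cyclotomic by way of $q^*Y\simeq Y$.

For $X\in\SH^\TT(S)$ put $W(X)=(X^\wedge_a[a^{-1}])^\wedge_b$ and
\[ \TC^-(X)=\Gamma(X^\wedge_a),\qquad X^{t\TT}=\Gamma(X^\wedge_a[a^{-1}]),\qquad\TP(X)=\Gamma W(X). \]
We write $\can$ for the composite $\TC^-(X)\to X^{t\TT}\to\TP(X)$. The object $q_*W(X)$ is $a$-complete because $q^*a=b$. It is the Tate construction for $\mu_p$ with its residual action; compare \cite{GR}.

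If $p\nmid n$, then $L$ has a nowhere vanishing equivariant section over $(L^p\smallsetminus0)\times(L^n\smallsetminus0)$. So $\1/(b,a_n)$ vanishes after inverting $a$, and $a_n$ is invertible on $W(X)$. Thus $X\to W(X)$ factors through $\Et\otimes X$. A cyclotomic structure therefore induces a map $X^\wedge_a\to q_*W(X)$. Applying $\Gamma$ gives $\varphi\colon\TC^-(X)\to\TP(X)$.

\begin{definition}
For a cyclotomic motivic spectrum $X$ we put
\[ \TC(X)=\fib\bigl(\can-\varphi\colon\TC^-(X)\to\TP(X)\bigr). \]
\end{definition}

In $\Sp^{S^1}$ the same formulas give $\TC^-(X)=X^{hS^1}$ and $\TP(X)=(X^{tC_p})^{hS^1}$. So when $uX$ is bounded below, they compute the usual $\TC$ after $p$-completion \cite[Corollary 1.5]{NS}. Each of these functors $F$ is lax symmetric monoidal, and exchange transformations provide multiplicative comparison maps $\rho F(X)\to F(\rho X)$.

This section proves the next two theorems. With the definition $\TCm(E)=\TC(T(E))$, they imply Theorem \ref{thm:A}.

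\begin{theorem}\label{thm:frobenius}
There is a functor $T$ from $\NAlg(S)$ to commutative algebras in cyclotomic motivic spectra with the following properties.
\begin{enumerate}
\item We have $uT(E)\simeq\Gm\odot E$, and $T$ preserves sifted colimits.
\item For a morphism of bases $g$, there is a natural cyclotomic map $g^*T(E)\to T(g^*E)$ that is inverted by $u$.
\item Over $\CC$, the cyclotomic spectrum in the sense of \cite{NS} that underlies $\Be\,T(E)$ is $\THH(\Be E)$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:finiteness}
Let $X$ range over the cyclotomic motivic spectra for which $uX$ is very effective.
\begin{enumerate}
\item $\TC(X)\otimes\1_r$ lies in $\Sigma^{-1}\SH(S)^\veff$.
\item The functor $X\mapsto\TC(X)\otimes\1_r$ preserves colimits.
\item For every realization $\rho$, the map $\rho\,\TC(X\otimes\1_r)\to\TC(\rho(X\otimes\1_r))$ is an equivalence.
\item The map $X^{t\TT}\otimes\1_r\to\TP(X)\otimes\1_r$ is an equivalence.
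\end{enumerate}
\end{theorem}

\subsection{The Frobenius}
We use Bachmann's norms for stacks \cite[\S3]{Bmackey}, and only for quotients of affine schemes by $\TT$. They extend $\SH$ to a functor on spans of such stacks with finite \'etale forward maps. The norms $h_\otimes$ are symmetric monoidal, preserve sifted colimits and extend Weil restriction. They take the Thom space and zero section of a vector bundle $\mathcal V$ to those of $h_*\mathcal V$.

\subsubsection{The equivariant object}
Let $\mathcal S$ be the category of smooth affine $\TT$-schemes over $S$, viewed as stacks over $B\TT$. As in \cite[\S7]{BH}, let $\NAlg^\TT(S)$ be the category of sections of $\SH$ over spans in $\mathcal S$ that are cocartesian over backward maps. The proofs of \cite[Proposition 7.6, Theorem 8.2]{BH} are formal, and they give the following.
\begin{itemize}
\item The category $\NAlg^\TT(S)$ is presentable. Its limits and sifted colimits are computed in $\SH^\TT(S)$.
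\item The adjunction $u\dashv e_*$ lifts to normed objects, and $ue_*A\simeq A^{\Gm}$ by smooth base change.
\end{itemize}
So $u\colon\NAlg^\TT(S)\to\NAlg(S)$ has a left adjoint $T$. The composite $uT$ is left adjoint to $(-)^\Gm$, which proves Theorem \ref{thm:frobenius}(1).

\subsubsection{Geometric fixed points are normed}
For $\mathcal X\in\mathcal S$, let $\mathcal X'$ be its pullback along $q$. This is the same scheme, with $\TT$ acting through the $p$-th power map. Let $\mathcal D(\mathcal X)$ be the category of $\Et$-modules in $\SH(\mathcal X')$.

\begin{lemma}
The functor $\Phi$ lifts to an endofunctor of $\NAlg^\TT(S)$.
\end{lemma}
\begin{proof}
Let $h\colon\mathcal Y\to\mathcal X$ be finite \'etale and let $p\nmid n$. The norm $h'_\otimes(a_n)$ is dual to the zero section of $L^n\otimes q^*h_*\OO$. Since $\mathcal X$ is affine over $B\TT$, the bundle $h_*\OO$ is a summand of a finite sum of characters. Hence $h'_\otimes(a_n)$ divides a product of classes $a_{n+pj}$, and it is invertible in $\mathcal D(\mathcal X)$.

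Norms are monoidal and preserve filtered colimits. So the localizations $\Et\otimes-$ are compatible with the $h'_\otimes$, and $\mathcal D$ inherits norms \cite[Proposition 6.16, Appendix D]{BH}. Thus $F=\Et\otimes q^*\colon\SH\to\mathcal D$ is a map of cocartesian fibrations over spans in $\mathcal S$. Its fiberwise right adjoints $q_*$ form a relative right adjoint \cite[\S7.3.2]{HA}.

Given $A\in\NAlg^\TT(S)$, we apply this right adjoint to the section $\mathcal X\mapsto\Et\otimes A_{\mathcal X'}$. By smooth base change, the result is cocartesian over each structure map $\mathcal X\to B\TT$, and hence over all backward maps.
\end{proof}

\subsubsection{The diagonal}
An affine scheme $V$, mapping to $B\TT$ through $e$, has $V'=V\times B\mu_p$. The map $\varepsilon\colon V\to V'$ is finite \'etale because $p$ is invertible. We thus have two functors $\SH(V)\to\mathcal D(V)$, namely $F$ and $N=\Et\otimes\varepsilon_\otimes$. Both are natural in spans of affine $\Z[1/p]$-schemes.

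\begin{lemma}\label{lem:diagonal}
There is an equivalence $F\simeq N$ that is natural in these spans.
\end{lemma}
\begin{proof}
Let $Y$ be a smooth affine $V$-scheme, and let $Y^{\mu_p}$ be the scheme of maps $\mu_p\to Y$. The functors $F$ and $N$ send $\Sigma^\infty_+Y$ to $\Et\otimes\Sigma^\infty_+Y$ and $\Et\otimes\Sigma^\infty_+Y^{\mu_p}$. The inclusion of constant maps $\delta\colon Y_+\to Y^{\mu_p}_+$ is natural in pointed maps. It is compatible with products, base change and Weil restriction.

We claim that $\Et\otimes\delta$ is invertible. If $\mu_p$ acts freely on a smooth quasi-affine scheme $U$, then $L$ descends to a line bundle on the scheme $U/\mu_p$. So $a$ is Zariski locally null there, and $\Et\otimes\Sigma^\infty_+U=0$. This applies to $Y^{\mu_p}\smallsetminus Y$, and to the complement of the zero section in the normal bundle $\mathcal N$ of $Y$. By purity \cite{Hoyois6}, the composite
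\[ Y_+\to Y^{\mu_p}_+\to Y^{\mu_p}/(Y^{\mu_p}\smallsetminus Y)\simeq\mathrm{Th}(\mathcal N) \]
is the zero section. Both the second map and the composite are inverted by $\Et$, which proves the claim.

On symmetric monoidal functors that preserve sifted colimits, restriction from $\SH(V)$ to the objects $Y_+$ is fully faithful \cite[Lemma 4.1]{BH}. This holds for every $V$ and every target. Spaces of natural transformations are limits of mapping spaces, so restriction is also a monomorphism on transformations of functors on spans. Hence $\Et\otimes\delta$ extends uniquely to $\SH$.
\end{proof}

Let $A\in\NAlg^\TT(S)$. The maps $\varepsilon$ form a cartesian transformation consisting of finite \'etale maps, and hence a transformation of functors on spans. So the norm maps $\varepsilon_\otimes A_V\to A_{V'}$ form a morphism of sections. The composite $F(uA)\simeq N(uA)\to\Et\otimes A_{(-)'}$ is adjoint to a natural map of normed spectra $\Delta\colon uA\to u\Phi A$. We define the Frobenius
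\[ \varphi\colon T(E)\to\Phi T(E) \]
to be the morphism in $\NAlg^\TT(S)$ adjoint to $E\to uT(E)\xrightarrow{\Delta}u\Phi T(E)$.

\begin{proof}[Proof of Theorem \ref{thm:frobenius}(2) and (3)]
(2) The unit $E\to g_*g^*E$ induces a map $T(E)\to g_*T(g^*E)$. Lemma \ref{lem:diagonal} is natural in $g$, so $\Delta$ is compatible with the exchange map $\Phi g_*\to g_*\Phi$. The two resulting normed maps $T(E)\to g_*\Phi T(g^*E)$ thus agree on $E$, and hence they agree. By adjunction we get a cyclotomic map $g^*T(E)\to T(g^*E)$. It is inverted by $u$ by Lemma \ref{lem:tensor-real}(1).

(3) The map $\Be E\to\Be\,uT(E)$ extends to an $S^1$-equivariant $\Einf$-map out of $\THH(\Be E)$. The unit $E\to(uT(E))^\Gm$ is induced by the action, so this extension is the equivalence of Lemma \ref{lem:tensor-real}(2).

By the full faithfulness used in Lemma \ref{lem:diagonal}, $\Be\circ\varepsilon_\otimes$ is the topological norm $N_e^{C_p}\circ\Be$ of \cite[\S9]{BH}. For the same reason, $F\simeq N$ realizes to the diagonal equivalence $\mathrm{id}\simeq\Phi^{C_p}N_e^{C_p}$. Its composite with the map to the Tate construction is lax symmetric monoidal, so it is the Tate diagonal \cite[Proposition III.3.1]{NS}.

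The realization of $\varphi$ is therefore an $S^1$-equivariant $\Einf$-map whose restriction to $\Be E$ is
\[ \Be E\to\bigl((\Be E)^{\otimes p}\bigr)^{tC_p}\to\THH(\Be E)^{tC_p}. \]
The second map here is induced by the $C_p$-equivariant $\Einf$-map extending $\Be E\to\THH(\Be E)$. This property characterizes the Frobenius of $\THH$ \cite[Corollary IV.2.3]{NS}.
\end{proof}

\subsection{Finiteness}
For $X\in\SH^\TT(S)$ put
\[ \Orb(X)=\fib\bigl(\TC^-(S^{-L}\otimes X)\xrightarrow{a}X^{t\TT}\bigr). \]
Since $X^{t\TT}=\colim_n\TC^-(S^{nL}\otimes X)$, we have
\begin{equation}\label{eq:orb}
\Orb(X)\simeq\colim_n\Sigma^{-1}\Gamma(S^{nL}\otimes X/a^{n+1}).
\end{equation}
By \eqref{eq:moda}, the layers of this filtration are $\Sigma^{2n-1,n}uX$ for $n\ge0$. It follows that $\Orb$ preserves colimits and commutes with realizations.

\begin{lemma}\label{lem:continuity}
Let $(X_m)$ be a tower in $\SH^\TT(S)$ or in $\Sp^{S^1}$. Suppose that the $uX_m$ are uniformly bounded below and that $\lim uX_m=0$. Then the towers $\TC^-(X_m)$, $X_m^{t\TT}$ and $\TP(X_m)$ have zero limit. So does $\TC(X_m)$ if the tower is cyclotomic.
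\end{lemma}
\begin{proof}
For $\TC^-$ this follows from \eqref{eq:moda} by exchanging limits. Each finite stage of \eqref{eq:orb} also has zero limit. The connectivity of the quotient of $\Orb(X_m)$ by the $n$-th stage tends to infinity with $n$, uniformly in $m$. Hence $\lim\Orb(X_m)=0$ by (C1), and so $\lim X_m^{t\TT}=0$. Finally, $\TP(X)$ is a limit of finite extensions of the functors $(S^{-jL^p}\otimes X)^{t\TT}$.
\end{proof}

\begin{definition}
A spectrum $Y\in\SH(S)$ is \emph{elementary} if it is a module over a ring spectrum $A$ such that $p_\epsilon=0$ in $\pi_{0,0}A$ and $\pi_{i,j}A=0$ for $i\ge2j>0$.
\end{definition}

\begin{example}\label{ex:elementary}
Every $\M\FF_p$-module is elementary. So is every object in the heart of the effective $t$-structure that is killed by $p_\epsilon$. In that case we take for $A$ the quotient of the unit of the heart by $p_\epsilon$.
\end{example}

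\begin{lemma}\label{lem:null}
Let $Y$ be elementary. Let $G$ be an exact functor on $\SH^\TT(S)$ that inverts every map inverted by $u$. Then $G$ sends $\psi\otimes Y$ and $b\otimes Y$ to zero.
\end{lemma}
\begin{proof}
The spectrum $\map(S^{-L^p},S^{-L}\otimes A^\wedge_a)$ is the limit of a tower with layers $\map(S^{2j,j},A)$ for $j\ge0$. For $j>0$ these have no homotopy in degrees $\ge0$. So $\pi_0$ of the limit injects into $\pi_{0,0}A$, where the class of $\psi$ is $p_\epsilon=0$.

Therefore $G(-\otimes Y)$ kills the map $S^{-L^p}\to S^{-L}\otimes A$. Since $Y$ is an $A$-module, $\psi\otimes Y$ factors through $S^{-L}\otimes A\otimes Y$ by way of this map. The claim for $b$ follows from \eqref{eq:psi}.
\end{proof}

\begin{proposition}\label{prop:elementary}
Let $X$ be cyclotomic, let $Y$ be elementary, and put $Z=X\otimes Y$. Then $Z^{t\TT}\simeq\TP(Z)$, and there is a fiber sequence
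\[ \Orb(Z)\to\TC(Z)\to uZ \]
that is natural in $X$. Moreover $\rho\,\TC(Z)\simeq\TC(\rho Z)$ for every realization $\rho$.
\end{proposition}
\begin{proof}
By Lemma \ref{lem:null}, $b$ is null on $Z^\wedge_a[a^{-1}]$, so this object is $b$-complete. This gives the first claim. The same argument applies to $\rho Z$.

By \eqref{eq:moda}, the fiber of $\TC(Z)\to uZ$ is the fiber of
\[ (\can-\varphi)\circ a\colon\TC^-(S^{-L}\otimes Z)\to\TP(Z). \]
The Frobenius comes from a map $Z^\wedge_a\to q_*W(Z)$, and $q^*a=b$. Hence $\varphi\circ a$ factors naturally as
\[ \TC^-(S^{-L}\otimes Z)\to\TP(S^{-L^p}\otimes Z)\xrightarrow{b}\TP(Z). \]
The second map is null, naturally in $X$. To see this, apply Lemma \ref{lem:null} to the functor $Z'\mapsto(X\mapsto\TP(X\otimes Z'))$. So the fiber in question is that of $\can\circ a$, which is $\Orb(Z)$.

For the last claim, we repeat the argument in the category of arrows, applying Lemma \ref{lem:null} to
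\[ Z'\mapsto\bigl(\rho\,\TP(X\otimes Z')\to\TP(\rho(X\otimes Z'))\bigr). \]
This exhibits the comparison map for $\TC$ as an extension of the comparison maps for $\Orb$ and $u$. Both are equivalences.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:finiteness}]
Since $\1_r$ is a retract of a Moore spectrum, tensoring with it commutes with all the functors involved. Take its Postnikov tower in the effective $t$-structure. The element $p_\epsilon$ is nilpotent on each homotopy object $\pi_n\1_r$. By Example \ref{ex:elementary}, $\pi_n\1_r$ is thus a finite extension of very effective elementary spectra.

By Proposition \ref{prop:elementary} and \eqref{eq:orb}, we have $\TC(X\otimes\Sigma^n\pi_n\1_r)\in\Sigma^{n-1}\SH^\veff$. They also show that the analogs of (2), (3) and (4) hold for $X\otimes\tau_{<n}\1_r$. By Lemma \ref{lem:continuity},
\[ \TC(X\otimes\1_r)\simeq\lim_n\TC(X\otimes\tau_{<n}\1_r). \]
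So Lemma \ref{lem:limit} gives
\begin{equation}\label{eq:remainder}
\TC(X\otimes\tau_{\ge n}\1_r)\in\Sigma^{n-1}\SH(S)^\veff .
\end{equation}
The case $n=0$ is (1).

In (2), (3) and (4), the cofiber of the map in question does not change when $\1_r$ is replaced by $\tau_{\ge n}\1_r$. After this replacement, both the source and the target have zero limit over $n$, by \eqref{eq:remainder} or Lemma \ref{lem:continuity}. Hence the cofiber is zero.
\end{proof}

\subsection{The sphere}
The spectrum $\Orb(\1)$ has one cell in each bidegree $(2n-1,n)$ with $n\ge0$. By Atiyah duality on $\P^n$, its $n$-th stage is $\Sigma^{1,1}\mathrm{Th}(\P^n,-\OO(1))$. It is thus a motivic version of $\Sigma\CC\P^\infty_{-1}$. The next proof adapts \cite[\S IV.3]{NS}.

\begin{proposition}\label{prop:sphere}
We have $\TCm(\1)\otimes\1_r\simeq(\1\oplus\Orb(\1))\otimes\1_r$, compatibly in $r$.
\end{proposition}
\begin{proof}
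We have $T(\1)=\1$, and the unit splits $\TC(\1)$ as $\1\oplus\fib((\can-\varphi)\circ a)$. For $Y\in\SH(S)$, the Frobenius lifts to a map $Y^\wedge_a\to q_*(Y^\wedge_a)$. Hence $\varphi\circ a=\can\circ a\circ\theta$, where $\theta$ is the composite
\[ \TC^-(S^{-L}\otimes Y)\to\TC^-(S^{-L^p}\otimes Y)\xrightarrow{\psi}\TC^-(S^{-L}\otimes Y). \]
If $Y$ is elementary, then $\theta=0$ by Lemma \ref{lem:null}. Passing up the Postnikov tower as before, we find that $1-\theta$ is invertible for $Y=\1_r$. So for this $Y$ the fiber of $(\can-\varphi)\circ a$ is the fiber of $\can\circ a$. By Theorem \ref{thm:finiteness}(4), the latter is $\Orb(\1)\otimes\1_r$.
\end{proof}

\section{Motivic Hochschild homology of rings}

In this section all spectra and rings are localized at $p$. This is harmless, because $\1_{(p)}$ is an idempotent normed spectrum \cite[\S12]{BH}. We refer to \cite[\S4]{BMS} for the quasisyntomic site and for quasiregular semiperfectoid rings. Our aim is the following result.

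\begin{theorem}\label{thm:THH}
Let $R$ be an animated commutative ring.
\begin{enumerate}
\item The spectrum $\Gm\odot\M R$ has constant slices.
\item The functor $R\mapsto\sigma_j(\Gm\odot\M R)^\wedge_p$ inverts $R\to R^\wedge_p$, and it is a sheaf on the quasisyntomic site.
\item If $S=\Spec\CC$ and $R$ is quasiregular semiperfectoid, then $\Fil^j(\Gm\odot\M R)\to\THH(R;\Z_p)$ is the $2j$-connective cover.
\item If the Frobenius of $\pi_0(R)/p$ is surjective, then $(\Gm\odot\M R)/p$ is convergent.
\end{enumerate}
\end{theorem}

\subsection{Polynomial rings}
Call a monic polynomial over a scheme \emph{split} if it is \'etale locally a product of monic linear factors. The strict henselizations of a smooth $S$-scheme are domains. Over such a scheme, monic factors of split polynomials are therefore split, and the linear factors are locally unique up to order.

Let $B\in\Sm_S$, let $Z\to B$ be finite \'etale, and let $n\colon Z\to\Z_{>0}$ be locally constant. Let $C=C(Z,n)$ be the $B$-scheme whose $V$-points are the monic polynomials of degree $n$ over $Z\times_BV$. It is a vector bundle over $B$. Let $F\subset C$ be the subpresheaf on $\Sm_S$ consisting of the split polynomials.

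\begin{lemma}\label{lem:split}
For every smooth map $C'\to C$, the map $\Sigma^\infty_+(F\times_CC')\to\Sigma^\infty_+C'$ is a $p$-local equivalence in $\SH(S)$.
\end{lemma}
\begin{proof}
Fix a $p$-local spectrum $A\in\SH(S)$ and put
\[ \mathcal K=\fib\Bigl(A_C\to\lim_{V\to F}(V\to C)_*A_V\Bigr)\in\SH(C). \]
For smooth $C'\to C$, the sections of $\mathcal K$ over $C'$ compute the $A$-cohomology of $C'/(F\times_CC')$ in all weights. So the formation of $\mathcal K$ from the pair $(C,F)$ commutes with smooth pullback, and we must show that $\mathcal K=0$.

We use the theorem of Elmanto and Khan \cite[Theorem 2.1.1]{EK}: a universal homeomorphism of $\Z[1/p]$-schemes induces an equivalence on $p$-local motivic spectra. We argue by induction on the \emph{defect} of $(Z,n)$, which is the maximum of $\sum_w(n(w)-1)$ over the geometric fibers of $Z\to B$.

Let $G$ be the Weil restriction of $\mathbb G_a$ along $Z\to B$. It acts on $C$ by translating the variable $z$, and this action preserves $F$. The orbit map $o\colon G\to C$, $c\mapsto(z-c)^n$, is finite and injective on geometric points. So it is a universal homeomorphism onto a closed subscheme $D\subset C$.

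We first show that $\mathcal K$ vanishes outside $D$. Let $x\notin D$, and let $g$ be the corresponding polynomial over the perfect closure $\kappa$ of the residue field of $x$. We can write $g=\prod_ig_i^i$ with the $g_i$ monic and $\prod_ig_i$ separable. Tuples $(g_i)$ of monic polynomials on $Z$ with separable product and $\sum_ii\deg g_i=n$ are parametrized by a smooth $B$-scheme $B'$. Over $B'$, let $Z'$ be the zero scheme of $\prod_ig_i$, and let $n'=i$ on the zeros of $g_i$. Since $x\notin D$, the pair $(Z',n')$ has smaller defect over the component of $B'$ containing our $\kappa$-point. We replace $B'$ by that component.

The norm of polynomials defines a map $C(Z',n')\to C\times_BB'$. \'Etale locally on $B'$ it is given by multiplying monic polynomials. It is therefore \'etale on the open set $C^\circ$ where the factors being multiplied are pairwise coprime. Thus $C^\circ\to C$ is smooth, and the preimage of $F$ consists of the split polynomials. By induction, $\mathcal K$ vanishes on $C^\circ$. The point $g$ lifts to the point $(z-w)^{n'}\in C^\circ(\kappa)$, where $w$ is the tautological root on $Z'$. Hence $\mathcal K$ vanishes over $\kappa$, and so it vanishes at $x$. By (C2), it vanishes outside $D$.

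Localization and the theorem of Elmanto and Khan now give $\mathcal K\simeq o_*o^*\mathcal K$. The action map and the projection $G\times_BC\to C$ are smooth and have the same preimage of $F$. So the two pullbacks of $\mathcal K$ agree. Restricting to the section $z^n$, we see that $o^*\mathcal K$ is pulled back from some $\mathcal K_0\in\SH(B)$. By homotopy invariance, $\mathcal K_0$ is the pushforward of $\mathcal K$ to $B$.

This pushforward is zero, because the homotopy $g(z)\mapsto t^ng(z/t)$ contracts both $C$ and $F$ onto the section $z^n$, over $B$. Hence $\mathcal K=0$.
\end{proof}

\begin{proposition}\label{prop:doldthom}
There is a $p$-local equivalence $\Gm\odot\1[\N]\simeq\1\oplus\bigoplus_{n\ge1}\Sigma^\infty_+\Gm$.
\end{proposition}
\begin{proof}
Let $\mathrm{Pol}=S\amalg\coprod_{n\ge1}\A^{n-1}\times\Gm$ be the multiplicative monoid of monic polynomials with invertible constant term. The polynomial $z-w$ over $\Gm$ defines a map of normed monoids $\Gm\odot\N\to\mathrm{Pol}$. We show that it is Nisnevich locally an equivalence onto the split polynomials. Since $\Gm\odot\1[\N]\simeq\1[\Gm\odot\N]$, the claim then follows from Lemma \ref{lem:split}.

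Let $U$ be a henselization of a smooth $S$-scheme, with strict henselization $\tilde U$ and fundamental group $\pi$. Each $\pi$-orbit $O\subset\Gm(\tilde U)$ is a finite \'etale $U$-scheme with a map to $\Gm$. For a normed monoid $N$, transfers along these schemes give a natural map of $\Einf$-monoids
\[ \bigoplus_ON(O)\to(\Gm\odot N)(U). \]
If $N$ is free on $V$, both sides are the groupoid of finite $\pi$-sets over $\Gm(\tilde U)\times V(\tilde U)$. Both sides preserve sifted colimits in $N$, so the map is always an equivalence.

Thus $(\Gm\odot\N)(U)$ is the discrete free commutative monoid on the orbits. The orbit $O$ is sent to $\prod_{w\in O}(z-w)$, and these polynomials freely generate the split elements of $\mathrm{Pol}(U)$.
\end{proof}

For a map of animated rings $P\to R$, we write $H(R/P)=\Gm\odot^{\M P}\M R$.

\begin{corollary}\label{cor:HKR}
If $P$ is a polynomial ring, then $H(R/P)$ has constant slices. There are natural equivalences of spectra $\sigma_jH(R/P)\simeq\wedge^j\LL_{R/P}[-j]$.
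\end{corollary}
\begin{proof}
Both sides preserve sifted colimits, so we may assume that $R$ is a finitely generated polynomial $P$-algebra. By Proposition \ref{prop:doldthom}, $H(R/P)$ is then a sum of spectra $\Sigma^{j,j}\M\Z$. Hence it has constant slices, and $\sigma_j$ is concentrated in degree $-j$.

By Lemmas \ref{lem:constant}(2) and \ref{lem:tensor-real}, we may compute $\sigma_j$ over $S_0$, and then over $\CC$. There the slice filtration realizes to the Postnikov filtration of $\mathrm{HH}(R/P)$, whose $j$-th homotopy group is $\Omega^j_{R/P}$.
\end{proof}

\begin{lemma}\label{lem:Hconv}
In the situation of Corollary \ref{cor:HKR}, suppose that the Frobenius of $\pi_0(R)/p$ is surjective. Then $H(R/P)/p$ is convergent.
\end{lemma}
\begin{proof}
We denote derived reduction modulo $p$ by a bar, so that $H(R/P)/p=H(\bar R/\bar P)$. Choose a map $P'=\bar P[y_\lambda^{1/p^\infty}]_\lambda\to\bar R$ that is surjective on $\pi_0$. The spectrum $H(\Z[y^{1/p^\infty}]/\Z)/p$ has $f_2=0$ by Proposition \ref{prop:doldthom}, and $s_1=0$ by Corollary \ref{cor:HKR}. It follows that $H(P'/\bar P)\simeq\M P'$, and hence that $H(\bar R/\bar P)\simeq H(\bar R/P')$.

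Let $\mathcal C$ be the category of $\M P'$-modules generated under colimits and extensions by the $\Sigma^{2n,n}\M P'$ with $n\ge0$. It is closed under tensor products, and $f_j$ sends its objects to $j$-connective spectra. So it suffices to show that $H(\bar R/P')\in\mathcal C$.

The $P'$-algebras $R'$ with $H(R'/P')\in\mathcal C$ are closed under colimits. The algebra $\bar R$ is obtained from $P'$ by attaching cells of dimension $\ge1$. It therefore lies in the closure under colimits of the Koszul quotients $P'\otimes_{\Z[y]}\Z$, and we need only treat these. We have
\[ H(\Z/\Z[y])\simeq\M\Z\otimes_{H(\Z[y]/\Z)}\M\Z[y]. \]
The augmentation ideal of $H(\Z[y]/\Z)$ over $\M\Z[y]$ is $\Sigma^{1,1}\M\Omega^1_{\Z[y]}$. So the $n$-th layer of the bar construction is $\Sigma^{2n,n}\M C_n$ for a connective $\Z[y]$-module $C_n$. After extension of scalars to $P'$, these layers lie in $\mathcal C$.
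\end{proof}

\subsection{Tensors relative to algebraic cobordism}\label{subsec:MGL}
The spectra $\MGL$ and $\KGL$ are normed \cite[Theorems 16.19 and 15.22]{BH}. We use the following $p$-local facts, for which see \cite{HoyoisHM,Spitzweck,Spslices,Bkgl}.
\begin{itemize}
\item We have $\M\Z\simeq\MGL/(x_1,x_2,\dots)$, where the $x_i$ are polynomial generators of the Lazard ring.
\item We have $s_d\MGL\simeq\Sigma^{2d,d}\M(\pi_{2d}\MU)$, multiplicatively, and $f_d\MGL\in\Sigma^{2d,d}\SH^\veff$.
\item We have $s_d\KGL\simeq\Sigma^{2d,d}\M\Z$. The spectrum $\kgl$ is very effective and stable under base change.
\end{itemize}

\begin{lemma}\label{lem:filtration}
Let $B\to B'$ be a map of effective normed spectra such that $f_dB$ and $f_dB'$ lie in $\Sigma^{2d,d}\SH^\veff$ for $d\ge0$. Then there is a natural filtration $\cdots\to Z_1\to Z_0=\Gm\odot^BB'$ with $Z_d\in\Sigma^{2d,d}\SH^\veff$. Its associated graded is $\Gm\odot^{s_\bullet B}s_\bullet B'$, and $Z_0/Z_1\simeq\Gm\odot^{s_0B}s_0B'$.
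\end{lemma}
\begin{proof}
We work with $\Z$-graded normed spectra \cite[\S\S13.3, 13.4]{BH}. There are natural maps $B[t^{\pm1}]\leftarrow f_\bullet B\to s_\bullet B$, where $t$ is the unit of $f_{-1}B=B$. They identify the outer terms with $f_\bullet B[t^{-1}]$ and $f_\bullet B/t$. The same holds for $B'$.

Put $Z=\Gm\odot^{f_\bullet B}f_\bullet B'$, with transition maps given by $t$. Extension of scalars gives
\[ Z[t^{-1}]\simeq(\Gm\odot^BB')[t^{\pm1}]\qquad\text{and}\qquad Z/t\simeq\Gm\odot^{s_\bullet B}s_\bullet B' . \]
The graded extended power $D_n$ multiplies degrees by $n$. So \eqref{eq:resolution} and the bar construction show that $Z_d\in\Sigma^{2d,d}\SH^\veff$. They also show that $Z/t$ vanishes in negative degrees and has the stated part in degree zero. In particular, $Z_0$ is the colimit of the $Z_d$.
\end{proof}

\begin{corollary}\label{cor:augmentation}
The fiber $J$ of $\Gm\odot\MGL\to\MGL$ lies in $\Sigma^{2,1}\SH^\veff$.
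\end{corollary}
\begin{proof}
Consider the unit $\MGL\to\MGL\otimes(\Gm\odot\MGL)\simeq\Gm\odot^{\MGL}\MGL^{\otimes2}$. It respects the filtrations of Lemma \ref{lem:filtration} and is an equivalence on $Z_0/Z_1$. So its cofiber lies in $\Sigma^{2,1}\SH^\veff$. This cofiber has $\MGL\otimes J$ as a retract, and the $\MGL$-module $J$ is a retract of $\MGL\otimes J$.
\end{proof}

We regard $\M R$ as a normed $\MGL$-algebra through $\MGL\to s_0\MGL=\M\Z$. For $m\ge0$, put
\[ B_m=\MGL^{\otimes(m+1)},\qquad P_m=\pi_{2*}\MU^{\otimes(m+1)},\qquad X^m=\Gm\odot^{B_m}\M R . \]
Here $P_m$ is viewed as an ungraded polynomial ring, and it maps to $R$ through its augmentation. Let $G^m_d$ be the $d$-th graded piece of the filtration on $X^m$ from Lemma \ref{lem:filtration}.

\begin{lemma}\label{lem:shear}
We have $\bigoplus_d\Sigma^{-2d,-d}G^m_d\simeq H(R/P_m)$, naturally in $R$.
\end{lemma}
\begin{proof}
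Let $\Pi=s_\bullet\KGL$. This is a graded normed $\M\Z$-algebra with a unit of bidegree $(2,1)$ in degree one. Hence every graded normed $\Pi$-algebra is extended from its degree zero part.

The degree zero part of $\Pi\otimes_{\M\Z}s_\bullet B_m$ is $\bigoplus_d\Sigma^{-2d,-d}s_dB_m$. By Lemma \ref{lem:MR}, it is $\M P_m$ as a normed spectrum. Extension of scalars now gives
\[ \Pi\otimes_{\M\Z}G^m\simeq\Pi\otimes_{\M\Z}H(R/P_m), \]
and we pass to degree zero.
\end{proof}

\subsection{Descent}
\begin{proof}[Proof of Theorem \ref{thm:THH}]
Put $X=\Gm\odot\M R$. The $X^m$ form the \v Cech conerve of $X\to X^0$. The fiber of this map is $J'=X\otimes_{\Gm\odot\MGL}J$. The fiber of $X\to\Tot_nX^\bullet$ is the $(n+1)$-st tensor power of $J'$ over $X$ \cite[Proposition 2.14]{MNN}. By Corollary \ref{cor:augmentation},
\begin{equation}\label{eq:tot}
\fib(X\to\Tot_nX^\bullet)\in\Sigma^{2n+2,n+1}\SH(S)^\veff .
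\end{equation}

(1) and (2). By \eqref{eq:tot}, we have $s_jX\simeq\Tot_ns_jX^\bullet$ for $n\ge j$. By Lemma \ref{lem:filtration}, $s_jX^m$ is a finite extension of the $s_jG^m_d$ with $d\le j$. By Lemma \ref{lem:shear} and Corollary \ref{cor:HKR}, $G^m_d$ has constant slices, and $\sigma_jG^m_d$ is a natural retract of
\begin{equation}\label{eq:forms}
\wedge^{j-d}\LL_{R/P_m}[d-j].
\end{equation}
This proves (1). After $p$-completion, the functors \eqref{eq:forms} have the properties in (2) \cite[Theorem 3.1, \S4]{BMS}. These properties pass to retracts, extensions and finite limits.

(3) Here $\LL_{R/\Z}[-1]$ is $p$-completely flat over $R$ \cite[Lemma 4.25]{BMS}. Since $\LL_{\Z/P_m}[-1]$ is free, $\LL_{R/P_m}[-1]$ is $p$-completely flat too. The complexes \eqref{eq:forms} are its divided powers, so their $p$-completions are discrete \cite[Lemma 4.7]{BMS}. Hence $\gr^jX^m$ is concentrated in degree $2j$. Put $Q^m=\Be(X^m)^\wedge_p$. Since $\Fil^jX^m$ is $j$-connective, it follows that $\Fil^jX^m\simeq\tau_{\ge2j}Q^m$.

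The ring $Q=\Be(X)^\wedge_p=\THH(R;\Z_p)$ has even homotopy \cite[Theorem 7.1]{BMS}. The ring $\THH_*(\MU)$ is exterior over $\MU_*$ on odd classes, finitely many in each degree. As in \cite{HRW}, the K\"unneth spectral sequence for $Q\otimes_{\THH(\MU)}\MU$ is concentrated in even degrees. It shows that this $Q$-module is free on even classes, with at least one class and finitely many in each degree. So the module is $p$-complete, and it equals $Q^0$.

Thus $\pi_*Q^\bullet$ is the Amitsur complex of a faithfully flat extension of $\pi_*Q$. We conclude that $\gr^jX\simeq\Tot\,\gr^jX^\bullet$ is concentrated in degree $2j$. Since $\Fil^jX$ is $j$-connective, this proves (3).

(4) By Lemmas \ref{lem:Hconv} and \ref{lem:shear}, each $G^m_d/p$ is convergent. By Lemmas \ref{lem:filtration} and \ref{lem:constant}(3), so is each $X^m/p$. We conclude by \eqref{eq:tot} and Lemma \ref{lem:constant}(3).
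\end{proof}

\section{Motivic topological cyclic homology of rings}

\subsection{The main theorem and first reductions}
We recall the filtration of \cite[Theorem 1.12, \S7]{BMS}. If $R$ is quasiregular semiperfectoid, then
\begin{equation}\label{eq:BMS}
\Fil^i_{\mathrm{BMS}}\TC(R;\Z_p)=\fib\bigl(\can-\varphi\colon\tau_{\ge2i}\TC^-(R;\Z_p)\to\tau_{\ge2i}\TP(R;\Z_p)\bigr).
\end{equation}
These rings form a basis of the quasisyntomic site \cite[Proposition 4.31]{BMS}, and the filtration is extended to that site as a sheaf. It extends further to all animated rings, as a functor to $p$-complete spectra that preserves sifted colimits and inverts $R\to R^\wedge_p$ \cite[\S5]{AMMN}. Its $i$-th graded piece is $\Z_p(i)(R)[2i]$.

From now on put $X=T(\M R)_{(p)}$. Since $uX$ is an $\M\Z$-module, its minus part vanishes for odd $p$. So Theorem \ref{thm:finiteness} applies to $X\otimes Y$, for any very effective $Y$, with $\1/p^r$ in place of $\1_r$.

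\begin{proposition}\label{prop:TCconstant}
The spectrum $\TCm(\M R)/p^r$ has constant slices. If the Frobenius of $\pi_0(R)/p$ is surjective, then it is the limit of its slice tower.
\end{proposition}
\begin{proof}
It suffices to treat $A=\TC(X)/p$. Let $I=\fib(\1\to\M\Z)_{(p)}$. By the description of $\M\Z_{(p)}$ in \S\ref{subsec:MGL}, the spectrum $I$ is built from $p$-local cells $S^{i,j}$ with $i\ge j\ge1$, with finitely many for each value of $i-j$.

We filter $A$ by the spectra $\TC(X\otimes I^{\otimes n})/p$. The $n$-th of these is $n$-effective, by Theorem \ref{thm:finiteness}(1). The $n$-th layer is $\TC(Z_n)$, where $Z_n=X\otimes I^{\otimes n}\otimes\M\FF_p$. By Theorem \ref{thm:THH}(1) and Lemma \ref{lem:constant}(1), $uZ_n$ has constant slices. By Proposition \ref{prop:elementary} and \eqref{eq:orb}, so does $\TC(Z_n)$. Each slice of $A$ involves only finitely many layers, so $A$ has constant slices.

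Now suppose that the Frobenius is surjective. Then $uZ_n$ is convergent, by Theorem \ref{thm:THH}(4) and Lemma \ref{lem:constant}(3). By the same lemma, so are $\Orb(Z_n)$ and $\TC(Z_n)$. Let $A_n$ be the quotient of $A$ by $\TC(X\otimes I^{\otimes n})/p$. It is convergent, so $A_n\simeq\lim_jA_n/f_jA_n$.

The maps $uX\otimes I^{\otimes(n+1)}\to uX\otimes I^{\otimes n}$ are null, because $uX$ is an $\M\Z$-module. So $A\simeq\lim_nA_n$ by Lemma \ref{lem:continuity}. Finally, $A_n/f_jA_n\simeq A/f_jA$ for $n\ge j$. Exchanging limits gives $A\simeq\lim_jA/f_jA$.
\end{proof}

By Theorem \ref{thm:A} and Lemma \ref{lem:constant}(2), the complex $\sigma_i(\TCm(\M R)/p^r)$ is the same over $S$, over $S_0$ and over $\CC$. It remains to prove Theorem \ref{thm:B} over $\CC$.

\subsection{Conclusion of the proof}
\begin{proof}[Proof of Theorem \ref{thm:B}]
Let $S=\Spec\CC$. By Theorem \ref{thm:A}, we have $\Fil^i\TC(X)\simeq\TC(R;\Z_p)$ for $i\le0$.

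Suppose first that $R$ is quasiregular semiperfectoid. Consider the functors $F$ for which $F(\Be X)^\wedge_p$ has even homotopy and the comparison map
\[ \Fil^iF(X)\to F(\Be X)^\wedge_p \]
is the $2i$-connective cover for every $i$. We show that $\TC^-$ and $\TP$ are among them.
\begin{itemize}
\item The functors $\Sigma^{2n,n}u$ have this property, by Theorem \ref{thm:THH}(3).
\item So do the functors $\Gamma(S^{nL}\otimes-/a^m)$. This follows from \eqref{eq:moda} by induction on $m$, since $\tau_{\ge2i}$ preserves fiber sequences of even spectra.
\item So do their limits $\TC^-(S^{nL}\otimes-)$. Indeed, $\Fil^i$ preserves limits by Theorem \ref{thm:levine}, and the transition maps are surjective on homotopy groups.
\item So does $(-)^{t\TT}$. Indeed, the cofiber of $\TC^-(S^{nL}\otimes X)\to X^{t\TT}$ lies in $\Sigma^{2n+2,n+1}\SH^\veff$. For $n\ge i$, its $\Fil^i$ is $(2n+2)$-connective, and so is its topological counterpart.
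\item So does $\TP$, by Theorem \ref{thm:finiteness}(4) and \cite[Lemma II.4.2]{NS}.
\end{itemize}
By Theorem \ref{thm:frobenius}(3), the comparison maps carry $\can$ and $\varphi$ to the classical maps. Since $\Fil^i$ is exact, $\Fil^i\TC(X)$ is naturally the fiber \eqref{eq:BMS}. On graded pieces this identification is $\Z$-linear, because $\gr^i\TC^-(X)$ and $\gr^i\TP(X)$ are both concentrated in degree $2i$.

Next let $R$ range over the quasisyntomic site. By Theorem \ref{thm:THH}(2), each functor $R\mapsto\gr^juX$ is a sheaf. The functor $\gr^i\TC^-(S^{nL}\otimes X)$ is a limit of finite extensions of shifts of these, so it is a sheaf. The functor $\gr^i\Orb(X)$ is a sheaf as well, because only the layers of \eqref{eq:orb} with $n\le i$ contribute to it. Hence $\gr^iX^{t\TT}\simeq\gr^i\TP(X)$ and $\gr^i\TC(X)$ are sheaves.

Since $\TC(R;\Z_p)$ is a sheaf \cite[\S3]{BMS}, every $\Fil^i\TC(X)$ is a sheaf. It agrees with $\Fil^i_{\mathrm{BMS}}$ on a basis, and therefore on all quasisyntomic rings.

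The same d\'evissage shows that $\Fil^i\TC(X)$ inverts $R\to R^\wedge_p$. So the two filtrations agree on finitely generated polynomial rings. Both preserve sifted colimits, ours by Theorem \ref{thm:A}. They therefore agree on all animated rings. Finally,
\[ \sigma_i(\TC(X)/p^r)\simeq\gr^i\TC(X)[-2i]/p^r\simeq\Z_p(i)(R)/p^r .\qedhere \]
\end{proof}

\begin{example}
We have $\Z_p(0)(\FF_p)\simeq\Z_p\oplus\Z_p[-1]$, and $\Z_p(i)(\FF_p)=0$ for $i>0$. So Theorem \ref{thm:B} and Proposition \ref{prop:TCconstant} give
\[ \TCm(\M\FF_p)^\wedge_p\simeq\M\Z^\wedge_p\oplus\Sigma^{-1}\M\Z^\wedge_p . \]
In the same way, $\TCm(\M\overline{\FF}_p)^\wedge_p\simeq\M\Z^\wedge_p$.
\end{example}

\subsection{Algebraic $K$-theory}
We need two more known results. The first combines theorems of Suslin, Nizio{\l} and Hesselholt; see \cite{HN}. It gives equivalences of ring spectra
\[ \TC(\OO_{\CC_p};\Z_p)\simeq K(\OO_{\CC_p})^\wedge_p\simeq K(\CC_p)^\wedge_p\simeq\ku^\wedge_p . \]
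Since $\OO_{\CC_p}$ is perfectoid, \eqref{eq:BMS} then shows that $\Z_p(i)(\OO_{\CC_p})\simeq\pi_{2i}\ku^\wedge_p$. The second is the motivic Snaith theorem \cite{GS,SO}. It says that $\KGL\simeq\Sigma^\infty_+\P^\infty[\beta^{-1}]$, where $\beta$ is the Bott element in bidegree $(2,1)$.

\begin{proof}[Proof of Theorem \ref{thm:C}]
Both sides are stable under base change modulo $p$, so we may assume that $S=S_0$. Put $A=\TCm(\M\OO_{\CC_p})^\wedge_p$. By Theorem \ref{thm:B} and Proposition \ref{prop:TCconstant}, $A$ is the limit of a tower with layers $\Sigma^{2i,i}\M\Z^\wedge_p$ for $i\ge0$.

The group $H^n(S_0,\Z(w))$ vanishes for $w<0$. It also vanishes for $n\ge2w$, unless $n=w=0$. So $\pi_{2j-1,j}$ vanishes on every layer, and $\pi_{2j,j}$ vanishes on every layer except the $j$-th. In particular, the tower is eventually surjective on $\pi_{2j+1,j}$. It follows that $\pi_{2j-1,j}A=0$, and that $\pi_{2j,j}A\simeq\Z_p$ is detected in the $j$-th slice. By Theorem \ref{thm:B}, pullback to $\CC$ followed by Betti realization is therefore a ring isomorphism
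\[ \pi_{2*,*}A\to\pi_{2*}\ku^\wedge_p . \]

The obstructions to orienting $A$ lie in the groups $\pi_{2j-1,j}A$, so $A$ is orientable. By the projective bundle formula, realization gives ring isomorphisms
\[ A^{0,0}\bigl((\P^\infty)^m\bigr)\simeq(\ku^\wedge_p)^0\bigl((\CC\P^\infty)^m\bigr)\qquad\text{for }m\ge0 . \]
Let $\ell\in A^{0,0}(\P^\infty)$ correspond to the tautological line bundle. Then $\ell$ restricts to $1$ at the base point, and its pullback along the multiplication of $\P^\infty$ is $\ell\times\ell$. So $\ell\colon\Sigma^\infty_+\P^\infty\to A$ is a map of homotopy ring spectra. It sends $\beta$ to a polynomial generator of $\pi_{2*,*}A$ over $\Z_p$, which we also call $\beta$. Passing to telescopes gives a map $\KGL\to A[\beta^{-1}]$, and hence maps
\[ \kgl\to f_0(A[\beta^{-1}])\leftarrow f_0A\to A . \]
We show that all three are equivalences modulo $p$.

For the third map, this holds because $A/p$ is effective.

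For the second, note that $\beta\colon\Sigma^{2,1}A/p\to A/p$ is an equivalence on $s_j$ for $j\ge1$. Both sides are the limits of their slice towers, so the cofiber is $\M\FF_p$. Thus the cofiber of $A/p\to A[\beta^{-1}]/p$ is built from the $\Sigma^{-2j,-j}\M\FF_p$ with $j\ge1$. These are killed by $f_0$.

The first map now gives a map $\kgl/p\to A/p$ that preserves the classes $\beta^j$ for $j\ge0$. On either side, $\beta^j$ generates $\sigma_j=\FF_p$. So the map is an equivalence on all slices. The target is the limit of its slice tower by Proposition \ref{prop:TCconstant}. The source is too, because $f_j\kgl\simeq\Sigma^{2j,j}\kgl$ is $j$-connective. Hence the map is an equivalence.

The last assertion of the theorem holds because $\map(\Sigma^\infty_+V,\kgl)\simeq K(V)$ for smooth $V$.
\end{proof}

\end{document}
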